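# One cannot hear local symmetry, simple connectivity, or orientability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the compact symmetric space $U(2)\times S^2$ is isospectral to the product of $SO(3)$ with a Berger sphere. Hence the Laplace spectrum of a closed manifold does not determine whether it is locally symmetric. We also construct a simply connected closed manifold isospectral to one with infinite fundamental group, and an orientable closed $4$-manifold isospectral to a non-orientable one. The last example answers a question of Bérard and Webb.

## 1. Introduction

Manifolds are connected and closed unless stated otherwise. Two Riemannian manifolds are *isospectral* if their Laplacians on functions have the same eigenvalues with multiplicity. A property is *audible* if it is determined by this spectrum.

### 1.1. Local symmetry

It has been an open problem whether a closed locally symmetric manifold can be isospectral to one that is not locally symmetric. The problem is stated by Arias-Marco and Schueth [AS2, AS3]. Gordon and Sutton [GS] ask the corresponding question for globally symmetric spaces.

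The best previous negative results are as follows.

- Gordon and Szabó [GSz] showed that local symmetry is inaudible for manifolds *with boundary*.
- For closed manifolds, Arias-Marco and Schueth showed that *weak* local symmetry is inaudible [AS1], and that the value of $\int|\nabla R|^2$ is inaudible [AS3]. They left open whether the vanishing of $\nabla R$ is audible.

There are also positive results. Constant curvature is audible in dimensions at most five, by Berger and Tanno [T]. Local symmetry is audible among locally homogeneous $3$-manifolds [LSS]. Bi-invariant metrics are spectrally isolated among left-invariant metrics [GSS].

Our main theorem settles both the local and the global question. Throughout, we use the bi-invariant metrics given by

$$\langle X,Y\rangle=-\operatorname{tr}XY\ \text{ on }\mathfrak u(n),\qquad \langle X,Y\rangle=-\tfrac12\operatorname{tr}XY\ \text{ on }\mathfrak{so}(n).$$

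Homogeneous quotients carry the induced (normal) metrics. In particular, $SO(3)/SO(2)$ is the unit sphere $S^2$. Put

$$B=U(2)/U(1),\qquad U(1)=\{\operatorname{diag}(e^{i\theta},1)\}.$$

This is $S^3$ with a Berger metric.

**Theorem 1.** *The compact symmetric space $U(2)\times S^2$ is isospectral to $B\times SO(3)$, which is not locally symmetric and does not even have parallel Ricci tensor. In every dimension $n\ge6$ there is a compact symmetric space isospectral to a homogeneous space that is not locally symmetric.*

### 1.2. The fundamental group

Isospectral manifolds can have non-isomorphic fundamental groups [V]. Colantonio and Lauret [CL] recently found such pairs among spherical space forms, where the two groups necessarily have the same order. I know of no earlier pair in which exactly one of the groups is trivial, or exactly one is finite.

Building on Sutton [Su], An, Yu and Yu [AYY] found isospectral simply connected homogeneous spaces that are not homeomorphic. Their examples begin in dimension $26$.

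**Theorem 2.**

1. *There are isospectral homogeneous metrics on $S^3\times S^3\times S^2$ and $S^3\times S^2\times S^2\times S^1$. Thus simple connectivity is inaudible.*
2. *For all coprime $a,b\ge1$ there are isospectral homogeneous $6$-manifolds whose fundamental groups have orders $2a$ and $2b$.*
3. *A left-invariant metric on $SU(3)$ is isospectral to a homogeneous metric on $S^3\times S^3\times S^2$. Thus isospectral simply connected homogeneous spaces can have different Betti numbers already in dimension $8$.*

### 1.3. Orientability

Bérard and Webb constructed Neumann isospectral surfaces *with boundary*, only one of which is orientable. They asked whether this can happen for closed manifolds [BW, §7]; see also [RS]. Doyle and Rossetti [DR] proved that it cannot happen for closed hyperbolic surfaces. Miatello and Rossetti [MR] gave flat examples for the Laplacian on $p$-forms for certain $p\ne0$.

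**Theorem 3.** *In every dimension $n\ge4$ there is a closed orientable Riemannian manifold isospectral to a closed non-orientable one.*

### 1.4. Method

The approach has parallels with Miatello and Podestá's work on Dirac operators on flat manifolds [MP]. They write each multiplicity as a character-weighted sum over the points of given norm in a shifted lattice. Only Fourier modes fixed by a deck transformation contribute to its trace, and many remaining terms cancel when a lattice vector is paired with its negative (see their Theorems 2.5 and 3.2). So little survives that quite different manifolds have the same spectrum.

We work with the scalar Laplacian on curved spaces. For Theorems 1 and 2, the half-sum of the positive roots provides the lattice shift, in place of the spin structure. Cancellation under sign changes then makes the heat kernel factor along a circle subgroup. For Theorem 3, we apply the fixed-mode computation to involutions of a nilmanifold instead of a torus.

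Related splittings of unitary-group expressions into orthogonal and symplectic parts occur in [AYY] and in random matrix theory [EL]. The proofs below use only standard facts about compact Lie groups, the harmonic oscillator, and Jacobi's two-square theorem.

## 2. Two factorizations of heat kernels

For $0<q<1$, write

$$Z_M(q)=\operatorname{Tr}q^{\Delta}=\sum_j q^{\lambda_j(M)}.$$

This function determines the spectrum, and $Z_{M\times M'}=Z_MZ_{M'}$. All series below converge absolutely.

Let $G$ be a compact connected Lie group with a bi-invariant metric, and let $\rho$ be half the sum of its positive roots. An irreducible representation $\pi$ of highest weight $\mu$ has Casimir eigenvalue $\lambda_\pi=|\mu+\rho|^2-|\rho|^2$. Denote its dimension by $d_\pi$ and its character by $\chi_\pi$, and put

$$K_G(g)=\sum_\pi d_\pi\,\chi_\pi(g)\,q^{\lambda_\pi}.$$

For a closed subgroup $H$, the Laplacian of the normal metric on $G/H$ is the Casimir operator on right $H$-invariant functions. By the Peter–Weyl theorem,

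$$Z_{G/H}(q)=\sum_\pi d_\pi\dim(V_\pi^H)\,q^{\lambda_\pi}=\int_HK_G(h)\,dh, \tag{1}$$

where $dh$ is the Haar probability measure.

Let $u(\theta)=\operatorname{diag}(e^{i\theta},1,\dots,1)\in U(n)$. Let $r(\theta)\in SO(n)$ be rotation by $\theta$ in the first coordinate plane. Put $E=\mathbb Z+\frac12$ and $s=\sin(\theta/2)$.

For our metrics the standard weight coordinates are orthonormal. Weyl's dimension and character formulas give the following table. Its last column is the character at $u(\theta)$ or $r(\theta)$, for $s\neq0$.

| $G$ | $\mu+\rho$ | $\lambda_\pi$ | $d_\pi$ | $\chi_\pi$ |
|---|---|---|---|---|
| $SO(3)$ | $x>0$ in $E$ | $x^2-\frac14$ | $2x$ | $\dfrac{\sin x\theta}{s}$ |
| $U(2)$ | $x>y$ in $E$ | $x^2+y^2-\frac12$ | $x-y$ | $\dfrac{e^{ix\theta}-e^{iy\theta}}{2is}$ |
| $SO(4)$ | $x>\lvert y\rvert$ in $\mathbb Z$ | $x^2+y^2-1$ | $x^2-y^2$ | $\dfrac{\cos y\theta-\cos x\theta}{2s^2}$ |
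| $U(3)$ | $x>y>z$ in $\mathbb Z$ | $x^2+y^2+z^2-2$ | $\frac12(x-y)(x-z)(y-z)$ | $\dfrac{(y-z)e^{ix\theta}+(z-x)e^{iy\theta}+(x-y)e^{iz\theta}}{-4s^2}$ |

The last character is obtained from Weyl's formula at $\operatorname{diag}(e^{i\theta},e^{i\epsilon},1)$ by letting $\epsilon\to0$.

Define

$$\psi(q)=\sum_{k\ge0}q^{k(k+1)}=\frac12\sum_{y\in E}q^{y^2-1/4}.$$

The set $E$ is the Dirac spectrum of the circle of length $2\pi$ with its antiperiodic spin structure, the simplest of the shifted lattices in [MP]. Recall also that the unit sphere $S^3$ has

$$Z_{S^3}(q)=\frac12\sum_{z\in\mathbb Z}z^2q^{z^2-1}.$$

**Lemma 4.** *For every $\theta$,*

$$K_{U(2)}(u(\theta))=\psi(q)\,K_{SO(3)}(r(\theta)), \tag{2}$$

$$K_{U(3)}(u(\theta))=Z_{S^3}(q)\,K_{SO(4)}(r(\theta)). \tag{3}$$

*Proof.* By continuity we may assume $s\ne0$.

The summand for $U(2)$ is symmetric in $x,y$ and vanishes when $x=y$. Extend the sum to $E^2$ and use the symmetry to combine the two exponentials. This gives

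$$K_{U(2)}(u(\theta))=\frac1{2is}\sum_{x,y\in E}(x-y)\,e^{ix\theta}\,q^{x^2-1/4}\,q^{y^2-1/4}.$$

The part with coefficient $-y$ cancels under $y\mapsto-y$. In the remaining part, the sum over $y$ equals $2\psi(q)$. Pairing $x$ with $-x$ now gives

$$K_{U(2)}(u(\theta))=\psi(q)\sum_{x\in E,\ x>0}2x\,\frac{\sin x\theta}{s}\,q^{x^2-1/4}.$$

This is (2).

The summand for $U(3)$ is symmetric in $x,y,z$ and vanishes when two of them coincide. Extend the sum to $\mathbb Z^3$ and divide by $6$. The three exponentials contribute equally, so

$$K_{U(3)}(u(\theta))=-\frac1{16s^2}\sum_{x,y,z\in\mathbb Z}(x-y)(x-z)(y-z)^2\,e^{ix\theta}\,q^{x^2+y^2+z^2-2}.$$

Monomials that are odd in $y$ or odd in $z$ cancel. The polynomial in the sum equals $(x^2-x(y+z)+yz)(y^2-2yz+z^2)$, and its surviving part is

$$x^2y^2+x^2z^2-2y^2z^2.$$

Interchanging $y$ and $z$ in the first term replaces this by $2z^2(x^2-y^2)$. Summing over $z$ and pairing $x$ with $-x$, we obtain

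$$K_{U(3)}(u(\theta))=-\frac{Z_{S^3}(q)}{4s^2}\sum_{x,y\in\mathbb Z}(x^2-y^2)\cos(x\theta)\,q^{x^2+y^2-1}.$$

The summand for $SO(4)$ is invariant under sign changes and under interchange of $x,y$. It vanishes when $|x|=|y|$. Hence

$$\begin{aligned}K_{SO(4)}(r(\theta))&=\frac14\sum_{x,y\in\mathbb Z}(x^2-y^2)\,\frac{\cos y\theta-\cos x\theta}{2s^2}\,q^{x^2+y^2-1}\\&=-\frac1{4s^2}\sum_{x,y\in\mathbb Z}(x^2-y^2)\cos(x\theta)\,q^{x^2+y^2-1}.\end{aligned}$$

Comparing the last two displays proves (3). ∎

## 3. Proof of Theorem 1

For coprime integers $a,b\ge0$, define the normal homogeneous $6$-manifold

$$M_{a,b}=\bigl(U(2)\times SO(3)\bigr)\big/H_{a,b},\qquad H_{a,b}=\{(u(a\theta),r(b\theta)):\theta\in\mathbb R/2\pi\mathbb Z\}.$$

**Proposition 5.** *The manifolds $M_{a,b}$ and $M_{b,a}$ are isospectral.*

*Proof.* By (1) and (2),

$$Z_{M_{a,b}}(q)=\frac{\psi(q)}{2\pi}\int_0^{2\pi}K_{SO(3)}(r(a\theta))\,K_{SO(3)}(r(b\theta))\,d\theta.$$

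The right side is symmetric in $a$ and $b$. ∎

We have $M_{0,1}=U(2)\times S^2$ and $M_{1,0}=B\times SO(3)$, so these two spaces are isospectral. The first is symmetric, being the product of a round sphere and a compact group with a bi-invariant metric.

To study the second, we compute the Ricci tensor of $B$. Let $E_{jk}$ be the matrix units. The isotropy algebra is $\mathfrak h=\mathbb R\,iE_{11}$. Its orthogonal complement $\mathfrak m$ in $\mathfrak u(2)$ has the orthonormal basis

$$e_1=\frac{E_{12}-E_{21}}{\sqrt2},\qquad e_2=\frac{i(E_{12}+E_{21})}{\sqrt2},\qquad e_3=iE_{22}.$$

The brackets are

$$[e_1,e_2]=iE_{11}-e_3,\qquad [e_3,e_1]=-e_2,\qquad [e_3,e_2]=e_1.$$

For orthonormal $X,Y\in\mathfrak m$, the sectional curvature of a normal homogeneous space is [CE, Chapter 3]

$$\sec(X,Y)=\tfrac14\bigl|[X,Y]_{\mathfrak m}\bigr|^2+\bigl|[X,Y]_{\mathfrak h}\bigr|^2.$$

Thus $\sec(e_1,e_2)=\frac54$ and $\sec(e_1,e_3)=\sec(e_2,e_3)=\frac14$. The isotropy group rotates the plane of $e_1,e_2$ and fixes $e_3$, so the Ricci tensor is diagonal in this basis. Its eigenvalues are

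$$\tfrac32,\quad\tfrac32,\quad\tfrac12.$$

Suppose the Ricci tensor were parallel. Its $\frac12$-eigenline would then be locally spanned by a parallel unit vector field $\xi$. A parallel field satisfies $R(\cdot,\cdot)\xi=0$, which contradicts $\operatorname{Ric}(\xi,\xi)=\frac12$.

Therefore neither $B$ nor $B\times SO(3)$ has parallel Ricci tensor, and neither is locally symmetric. Taking products with a flat torus gives every dimension $n\ge6$. ∎

**Remarks.**

1. Evaluating (2) at $\theta=0$, and averaging it over $\theta$, gives respectively
   $$Z_{U(2)}=\psi\,Z_{SO(3)},\qquad Z_B=\psi\,Z_{S^2}. \tag{4}$$
   So the common heat trace in Theorem 1 is
   $$\sum_{i,j,k\ge0}(2i+1)^2(2j+1)\,q^{i(i+1)+j(j+1)+k(k+1)}=1+13q^2+39q^4+58q^6+\cdots.$$

2. The first three heat invariants give an independent check. Both spaces have volume $32\pi^4$, scalar curvature $5$, and $|R|^2-|\operatorname{Ric}|^2=2$.

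3. The space $B\times SO(3)$ has positive Ricci curvature. The space $U(2)\times S^2$ has fundamental group $\mathbb Z$, so by Myers' theorem it admits no such metric. The existence of a metric of positive Ricci curvature is therefore also inaudible.

## 4. Proof of Theorem 2

**Part 1.** Let $C$ be the circle of length $\sqrt2\,\pi$, so that $Z_C(q)=\sum_{n\in\mathbb Z}q^{2n^2}$. We use the classical identity

$$\psi(q)^2=\psi(q^2)\,Z_C(q). \tag{5}$$

To prove it, substitute $v=(x+y)/2$ and $w=(x-y)/2$. This is a bijection from $E^2$ onto $(E\times\mathbb Z)\sqcup(\mathbb Z\times E)$, and $x^2+y^2=2v^2+2w^2$. Hence

$$4q^{1/2}\psi(q)^2=\sum_{x,y\in E}q^{x^2+y^2}=2\sum_{v\in E}q^{2v^2}\sum_{w\in\mathbb Z}q^{2w^2}=4q^{1/2}\psi(q^2)Z_C(q).$$

Write $\widehat M$ for $M$ with its metric tensor multiplied by $\frac12$, so that $Z_{\widehat M}(q)=Z_M(q^2)$. By (4) and (5),

$$\begin{aligned}Z_B(q)^2\,Z_{S^2}(q^2)&=Z_{S^2}(q)^2\,\psi(q^2)\,Z_C(q)\,Z_{S^2}(q^2)\\&=Z_B(q^2)\,Z_{S^2}(q)^2\,Z_C(q).\end{aligned}$$

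Thus the homogeneous spaces

$$B\times B\times\widehat{S^2}\qquad\text{and}\qquad\widehat B\times S^2\times S^2\times C$$

are isospectral. Since $B$ is diffeomorphic to $S^3$, this proves Part 1.

**Part 2.** The loops $u$ and $r$ generate $\pi_1(U(2))=\mathbb Z$ and $\pi_1(SO(3))=\mathbb Z/2$. The homotopy sequence of the circle bundle $U(2)\times SO(3)\to M_{a,b}$ gives

$$\pi_1(M_{a,b})\cong\mathbb Z^2/\langle(a,b),(0,2)\rangle.$$

For $a\ge1$ this group has order $2a$. Now apply Proposition 5.

**Part 3.** Average (3) over $\theta$ and use (1). It follows that

$$U(3)/u(\mathbb R)\qquad\text{and}\qquad S^3\times\bigl(SO(4)/SO(2)\bigr)$$

are isospectral.

Every element of $U(3)$ is uniquely a product of an element of $SU(3)$ and an element of $u(\mathbb R)$. So $SU(3)$ acts simply transitively by isometries on the first space, which is therefore $SU(3)$ with a left-invariant metric.

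The Stiefel manifold $SO(4)/SO(2)$ is the unit tangent bundle of $S^3$. Since $S^3$ is parallelizable, it is diffeomorphic to $S^3\times S^2$.

Both $8$-manifolds are simply connected. Their second Betti numbers are $0$ and $1$. ∎

## 5. Proof of Theorem 3

For an isometry $g$ of a manifold $X$, put $T_g=\operatorname{Tr}(g^*q^\Delta)$. If $g$ is a fixed-point-free involution, projection onto the invariant functions gives

$$Z_{X/\langle g\rangle}=\tfrac12\,(Z_X+T_g). \tag{6}$$

We construct two such involutions with the same trace, one preserving orientation and one reversing it.

### 5.1. The manifolds

Put $A=2\sqrt2$ and $L=\sqrt2\,\pi$, so that $AL=4\pi$. Give $\mathbb R^3$ the Heisenberg metric

$$dx^2+dy^2+(dz-x\,dy)^2.$$

For $a,b,c\in\mathbb Z$, the maps

$$\gamma_{a,b,c}(x,y,z)=(x+aA,\ y+bL,\ z+aAy+2\pi c)$$

are orientation-preserving isometries. They satisfy

$$\gamma_{a,b,c}\,\gamma_{a',b',c'}=\gamma_{a+a',\,b+b',\,c+c'+2ab'}.$$

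They form a group $\Gamma$ acting freely, properly and cocompactly. Let $N=\Gamma\backslash\mathbb R^3$.

Consider the orientation-preserving isometries

$$\sigma(x,y,z)=(-x,-y,z+\pi),\qquad\tau(x,y,z)=(-x,\,y+L/2,\,-z).$$

Direct substitution gives

$$\sigma\gamma_{a,b,c}\sigma^{-1}=\gamma_{-a,-b,c},\qquad\tau\gamma_{a,b,c}\tau^{-1}=\gamma_{-a,b,a-c},\qquad\sigma^2=\gamma_{0,0,1},\qquad\tau^2=\gamma_{0,1,0}.$$

So both maps induce involutions of $N$.

The involution $\sigma$ has no fixed point on $N$. Indeed, if $\gamma_{a,b,c}\sigma$ fixed $(x,y,z)$, then

$$y=bL/2\qquad\text{and}\qquad\pi-aAy+2\pi c=0.$$

The first equation gives $aAy=2\pi ab$, which makes the second impossible.

Let $C=\mathbb R/L\mathbb Z$, as in Section 4. On $X=N\times C$ define the isometric involutions

$$g_+(p,w)=(\tau p,\ w+L/2),\qquad g_-(p,w)=(\sigma p,\ -w).$$

Both are free: $g_+$ has no fixed point on the second factor, and $g_-$ has none on the first. The map $g_+$ preserves the orientation of the connected manifold $X$, while $g_-$ reverses it. Therefore

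$$M_+=X/\langle g_+\rangle\ \text{ is orientable},\qquad M_-=X/\langle g_-\rangle\ \text{ is non-orientable}.$$

### 5.2. An eigenbasis on $N$

The spectrum of $N$ is known [GW]. We derive an explicit eigenbasis because we need the action of the involutions on it.

The orthonormal frame $\partial_x,\ \partial_y+x\partial_z,\ \partial_z$ is divergence-free, so

$$\Delta=-\partial_x^2-(\partial_y+x\partial_z)^2-\partial_z^2.$$

Fourier expansion in $z$ gives $L^2(N)=\bigoplus_{m\in\mathbb Z}\mathcal H_m$. The elements of $\mathcal H_m$ have the form

$$f=e^{imz}\sum_{n\in\mathbb Z}f_n(x)\,e^{i\sqrt2\,ny},\qquad f_{n+2m}(x)=f_n(x+A).$$

The condition on the $f_n$ expresses invariance under $\gamma_{1,0,0}$.

The space $\mathcal H_0$ has the orthogonal eigenbasis

$$e_{\xi,n}=e^{i(\xi x+\sqrt2\,ny)},\qquad\xi\in\tfrac{2\pi}{A}\mathbb Z,\quad n\in\mathbb Z,$$

with eigenvalues $\xi^2+2n^2$.

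For $m\ne0$, the map $f\mapsto(f_n)_{0\le n<2|m|}$ identifies $\mathcal H_m$ with $L^2(\mathbb R)^{2|m|}$, isometrically up to a constant factor. The Laplacian acts on $f_n$ as

$$-\frac{d^2}{dx^2}+(mx+\sqrt2\,n)^2+m^2.$$

Let $h_{m,j}$, for $j\ge0$, be the Hermite eigenfunctions of $-d^2/dx^2+m^2x^2$. The function $h_{m,j}$ has eigenvalue $|m|(2j+1)$ and parity $(-1)^j$. Then $\mathcal H_m$ has the orthogonal eigenbasis

$$F_{m,j,k}=e^{imz}\sum_{n\equiv k\ (\mathrm{mod}\ 2m)}h_{m,j}\Bigl(x+\frac{\sqrt2\,n}{m}\Bigr)e^{i\sqrt2\,ny},\qquad j\ge0,\quad k\in\mathbb Z/2m\mathbb Z.$$

The eigenvalue of $F_{m,j,k}$ is $|m|(|m|+2j+1)$.

### 5.3. The traces

Put

$$\vartheta=\sum_{n\in\mathbb Z}(-1)^nq^{2n^2}.$$

**Lemma 6.** *On $N$ we have $T_\tau=\vartheta$ and $T_\sigma=\vartheta^2$.*

*Proof.* The operator $\tau^*$ interchanges $\mathcal H_m$ and $\mathcal H_{-m}$, so only $\mathcal H_0$ contributes to $T_\tau$. There $\tau^*e_{\xi,n}=(-1)^ne_{-\xi,n}$. Only the modes with $\xi=0$ contribute, and their sum is $\vartheta$.

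For $\sigma$ we have

$$\sigma^*e_{\xi,n}=e_{-\xi,-n},\qquad\sigma^*F_{m,j,k}=(-1)^{m+j}F_{m,j,-k}.$$

In $\mathcal H_0$ only the constant function contributes. For each $m\ne0$, exactly two residues satisfy $k\equiv-k\pmod{2m}$, namely $0$ and $m$. Adding the contributions of $m$ and $-m$ gives

$$T_\sigma=1+4\sum_{m\ge1}\sum_{j\ge0}(-1)^{m+j}q^{m(m+2j+1)}. \tag{7}$$

All exponents in (7) are even. Fix $\nu\ge1$. The pairs $(m,j)$ with $m(m+2j+1)=2\nu$ correspond bijectively to the odd positive divisors $d$ of $\nu$, through

$$\{m,\ m+2j+1\}=\{d,\ 2\nu/d\}.$$

Under this correspondence $m+j=(d-1)/2+\nu/d$. Since $d$ is odd, $\nu/d\equiv\nu\pmod2$. So the coefficient of $q^{2\nu}$ in (7) is

$$(-1)^\nu\cdot4\sum_{d\mid\nu,\ d\text{ odd}}(-1)^{(d-1)/2}.$$

Jacobi's two-square theorem [HW, Theorem 278] states that

$$4\sum_{d\mid\nu,\ d\text{ odd}}(-1)^{(d-1)/2}=\#\{(n_1,n_2)\in\mathbb Z^2:n_1^2+n_2^2=\nu\}.$$

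Every such pair satisfies $(-1)^{n_1+n_2}=(-1)^\nu$. Hence $T_\sigma$ and $\vartheta^2$ have the same coefficient of $q^{2\nu}$. Both have constant term $1$. ∎

On $C$, use the eigenbasis $e^{i\sqrt2\,nw}$. The half-turn $w\mapsto w+L/2$ multiplies the $n$th mode by $(-1)^n$, so its trace is $\vartheta$. The reflection $w\mapsto-w$ interchanges the modes $n$ and $-n$, so its trace is $1$. Traces multiply on products, and Lemma 6 gives

$$T_{g_+}=T_\tau\cdot\vartheta=\vartheta^2=T_\sigma\cdot1=T_{g_-}.$$

By (6), $M_+$ and $M_-$ are isospectral. Taking products with a flat torus gives every dimension $n\ge4$. ∎

## 6. What is not settled here

The symmetric space in Theorem 1 has a flat local factor. Our examples do not decide whether a symmetric space of compact type, such as a round sphere, can be isospectral to a manifold that is not locally symmetric. They also do not decide the audibility of orientability in dimensions two and three.
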